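\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{booktabs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\textnormal{\textsf{OPT}}}
\newcommand{\Refine}{\textnormal{\textsf{Refine}}}
\newcommand{\Advance}{\textnormal{\textsf{Advance}}}
\newcommand{\LowRank}{\textnormal{\textsf{LowRank}}}

\title{An $n(\log n)^{1/2+o(1)}$ Comparison Algorithm for\\ Minimum-Weight Matroid Basis, and a Matching Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

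\begin{document}
\maketitle

\begin{abstract}
We show that a minimum-weight basis of any $n$-element matroid can be found with $n(\log n)^{1/2+o(1)}$ expected weight comparisons and polynomially many independence queries. This improves on the $n\log n$ comparisons of the greedy algorithm. We also show that the exponent $1/2$ is optimal: every randomized algorithm making at most $2^{n^{0.99}}$ queries needs $\Omega(n\sqrt{\log n})$ comparisons, and $O(n)$ comparisons require $2^{\Omega(n)}$ queries. Thus the linear bound for minimum spanning trees, recently made deterministic by Khanna, Putterman and Song, has no efficient extension to matroids given by an oracle, even with randomness.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

The minimum spanning tree (MST) problem is the best-known case of the \emph{minimum-weight basis} problem. Here we are given a matroid $M$ on a set $E$ of $n$ elements, together with weights $w\colon E\to\mathbb{R}$, and we want a basis of least total weight. As usual, $M$ is presented by an oracle that says whether a set is independent, and the weights can only be compared in pairs.

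The greedy algorithm solves the problem by sorting, with $O(n\log n)$ comparisons. For graphs, sorting is avoidable. Karger, Klein and Tarjan~\cite{KKT95} achieved linear expected time, and Khanna, Putterman and Song~\cite{KPS26} recently achieved linear time deterministically. Both algorithms alternate between discarding edges by the cycle property and contracting edges by Bor\r{u}vka steps. The cycle property holds in every matroid, but a general matroid has no vertices on which to run a Bor\r{u}vka step. This leaves a basic question about greedy optimization:

\begin{center}
\emph{How many comparisons does an efficient algorithm need to find a minimum-weight basis?\\ Is it $n$, as for spanning trees, or $n\log n$, as for sorting?}
\end{center}

To our knowledge, neither answer had been ruled out for algorithms that make polynomially many oracle queries. We show that both are wrong, and we determine the exponent of the logarithm.

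\begin{theorem}\label{thm:main}
There is a randomized algorithm that always finds a minimum-weight basis of an $n$-element matroid, makes polynomially many independence queries, and in expectation makes
\[
n\sqrt{\log n}\cdot 2^{O((\log\log\log n)^2)}\;=\;n(\log n)^{1/2+o(1)}
\]
weight comparisons. Its expected running time is polynomial.
\end{theorem}

The lower bound allows rank queries, bounded error and unlimited computation. It holds already for \emph{nested} matroids, which are defined by capacities on a chain of sets. These are transversal, and hence representable over the reals.

\begin{theorem}\label{thm:lower}
Let $\log n\le q\le 2^{-32}n$. Suppose a randomized algorithm makes at most $2^q$ rank queries and, on every weighted $n$-element nested matroid, finds a minimum-weight basis with probability at least $2/3$. Then on some input it makes $\Omega\big(n\sqrt{\log(n/q)}\big)$ comparisons in expectation.
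\end{theorem}

In particular, an algorithm with $O(n)$ comparisons must make $2^{\Omega(n)}$ queries. By contrast, a graph can be recovered from its matroid with polynomially many queries~\cite{Sey81}, so graphic matroids need only $O(n)$ comparisons in this same model. The two theorems also give the dependence on the rank.

\begin{corollary}\label{cor:rank}
For $1\le r\le n/2$, consider always-correct randomized algorithms with polynomially many queries, on $n$-element matroids of rank at most $r$. Then $O(n)+r(\log n)^{1/2+o(1)}$ expected comparisons suffice, and $\Omega(n+r\sqrt{\log n})$ are necessary.
\end{corollary}

These results have three limits. The algorithm is randomized, and we give no deterministic counterpart. A factor $2^{O((\log\log\log n)^2)}$ separates the two bounds. Finally, the lower bound says nothing when the whole matroid is known in advance, and we do not decide whether every fixed matroid has a comparison tree of linear depth.

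\subsection{A brief history of the problem}

Rado~\cite{Rad57}, Gale~\cite{Gal68} and Edmonds~\cite{Edm71} showed that the greedy algorithm is correct on matroids, and that this property characterizes them. Sorting is still the standard general method; see, for example, its recent use in~\cite{CdG25}. Table~\ref{tab:history} lists the relevant bounds.

\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}p{.55\linewidth}p{.39\linewidth}@{}}
\toprule
\textbf{Result} & \textbf{Comparisons}\\
\midrule
Greedy algorithm~\cite{Rad57,Gal68,Edm71} & $O(n\log n)$\\
Sampling~\cite{Kar98} with set maxima~\cite{GKKS93} & $O(n+r\log n\log(2n/r))$ expected\\
This paper, upper bound & $O(n)+r(\log n)^{1/2+o(1)}$ expected\\
This paper, lower bound ($r\le n/2$) & $\Omega(n+r\sqrt{\log n})$ expected\\
\midrule
\multicolumn{2}{@{}l}{\emph{Other settings}}\\
Verifying a given basis~\cite{GKKS93} & $O(n)$ expected\\
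Graphs, randomized~\cite{KKT95} & $O(n)$ expected\\
Graphs, deterministic~\cite{KPS26} & $O(n)$\\
Known matroid, deterministic lower bound~\cite{Zad26} & more than $1.99n$\\
\bottomrule
\end{tabular}
\caption{Bounds for $n$ elements and rank at most $r$. The first block concerns arbitrary matroids and polynomially many oracle queries.}
\label{tab:history}
\end{table}

\paragraph{Verification.}
A basis is optimal exactly when each element outside it is the heaviest in its fundamental circuit. Checking this is an instance of the \emph{set maxima} problem of Graham, Yao and Yao~\cite{GYY80}. Koml\'os~\cite{Kom85} solved the graphic case with linearly many comparisons. Goddard, Kenyon, King and Schulman~\cite{GKKS93} solved the general case with linearly many comparisons in expectation. Theorem~\ref{thm:lower} therefore separates finding an optimal basis from verifying one.

\paragraph{Random sampling.}
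Karger~\cite{Kar98} developed sampling and filtering for arbitrary matroids, in the spirit of Clarkson's algorithm for linear programming~\cite{Cla95}. The method reduces a problem of rank $r$ to problems with $O(r)$ elements. By duality it also handles small corank. It gains nothing when $r=n/2$, which is the range where graph algorithms turn to Bor\r{u}vka steps.

\paragraph{Comparison trees for a known input.}
Pettie and Ramachandran~\cite{PR02} proved that the time complexity of MST equals, up to a constant factor, its comparison complexity when the graph is known. Khanna, Putterman and Song~\cite{KPS26} proved that the latter is linear, using exhaustive search to choose the comparisons. Zadeh~\cite{Zad26} then placed the cost per edge between $1.641$ and $5.824$, and gave matroids that need more than $1.99$ comparisons per element. We know of no earlier superlinear lower bound for general matroids.

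\subsection{Technical Overview}

\paragraph{Why a Square Root Appears}
Splitting the elements at the median weight breaks the problem into two minors, and sorting amounts to $\log n$ levels of such splits. Consider the probability that an element lies in a random basis consistent with the splits made so far. Informally, if level $j$ changes these probabilities by about $\delta_j$, then about $\delta_jn$ comparisons let the oracle reveal the entire split. The probabilities behave like bounded martingales, so $\sum_j\delta_j^2=O(1)$, and hence $\sum_j\delta_j=O(\sqrt{\log n})$. Both proofs make this picture precise.

\paragraph{Skipping Levels}
We cannot touch every element at every level. Instead, we sort a sample of pivots and use them to give each element an unknown \emph{label} of $L\approx\log n$ bits. We then reveal $b\approx\sqrt L$ bits at a time.

The key observation is that a basis which is optimal for the labels nearly determines them. An element outside such a basis has the same label as the heaviest element of its fundamental circuit. Set maxima finds all these heaviest elements at linear cost. We look up their labels by binary search, and we can afford to do so because the cycle property then removes them for good. A dual argument labels the elements inside the basis.

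\paragraph{Finding a Basis Without the Labels}
We start each stage from the greedy basis for a random order. A potential argument shows that, over all $b$ stages, these starting bases are a total of $O(n\sqrt b)$ exchanges away from optimal ones. If a basis is $\Delta$ exchanges from optimal, then two nested uses of sampling, one primal and one dual, reduce the stage to subproblems on roughly $\Delta$ elements. Their labels have only $b$ bits, and we solve them recursively. Up to factors of $\log L$, the cost per element satisfies $f(L)\le b+\sqrt b\,f(b)$, which gives $f(L)=L^{1/2+o(1)}$.

\paragraph{Hiding the Splits}
For the lower bound, we let the ratio of rank to size follow a random walk down the tree of splits, with steps $\delta\approx1/\sqrt{\log n}$. The lighter half always gets the larger ratio. A rank query can then detect a split only if it is biased toward the lighter half by a $\delta$ fraction of the elements. Creating that bias takes about $\delta n$ comparisons per level. Concealing a partition from a matroid oracle by concentration goes back to Karp, Upfal and Wigderson~\cite{KUW88}. Here we must conceal it from an algorithm that is also comparing weights.

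\section{Preliminaries}

Logarithms are to base two. We break ties by element index, so weights are distinct and the minimum-weight basis $\OPT(M)$ is unique.

\paragraph{Matroids.}
We use standard facts from~\cite{Oxl11}. Restriction, contraction, deletion and the dual are written $M|X$, $M/X$, $M\setminus X$ and $M^*$. For a basis $B$ and $a\notin B$, the fundamental circuit $C(a,B)$ is the unique circuit in $B+a$. For $e\in B$, the fundamental cocircuit is
\[
C^*(e,B)=\{e\}\cup\{a\notin B: e\in C(a,B)\}.
\]
An oracle for any minor of $M$ or $M^*$ can be simulated with polynomially many queries to $M$.

Let $c\colon E\to\mathbb{R}$ be a function that may have ties. A basis is \emph{$c$-optimal} if it minimizes $c(B)=\sum_{e\in B}c(e)$. Adapting a term from~\cite{KPS26}, we say that $X$ \emph{supports} $a$ (under $c$) if $\{x\in X:c(x)\le c(a)\}$ spans $a$. If $X$ supports every element of $Y$ and $Y$ supports $a$, then $X$ supports $a$. A basis $B$ supports $a\notin B$ exactly when $c(e)\le c(a)$ for all $e\in C(a,B)$.

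Let $M^c$ be the direct sum, over the values $t$ of $c$, of the minors $(M|\{c\le t\})/\{c<t\}$.

\begin{fact}[Optimality]\label{fact:opt}
For a basis $B$ of $M$, the following are equivalent: $B$ is $c$-optimal; $B$ supports every element; $B$ is a basis of $M^c$; $E\setminus B$ is a $(-c)$-optimal basis of $M^*$.
\end{fact}

\begin{fact}[Cycle and cut properties]\label{fact:cycle}
The heaviest element of a circuit is not in $\OPT(M)$, and the lightest element of a cocircuit is in $\OPT(M)$. If $K\subseteq\OPT(M)$ and $D\cap\OPT(M)=\varnothing$, then $\OPT(M)=K\cup\OPT(M/K\setminus D)$, and adding $K$ to any basis of $M/K\setminus D$ gives a basis of $M$.
\end{fact}

\begin{fact}[Bijective exchange~\cite{Bru69}]\label{fact:exchange}
For any bases $B,B'$, there is a bijection $\phi\colon B\setminus B'\to B'\setminus B$ such that $B-e+\phi(e)$ is a basis for every $e\in B\setminus B'$.
\end{fact}

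\paragraph{Set maxima.}
We use the following theorem, and its mirror image for minima. It involves no oracle queries.

\begin{theorem}[\cite{GKKS93}]\label{thm:setmax}
Given at most $n$ nonempty subsets of $n$ elements with distinct weights, a Las Vegas algorithm finds the heaviest element of every subset with $O(n)$ expected comparisons, in expected polynomial time.
\end{theorem}

\paragraph{Rulers and labels.}
A \emph{ruler} of depth $L$ is a list of pivots $p_1\le\dots\le p_{2^L-1}$ whose order is known. Pivots may be infinite, and no pivot equals a weight. Comparing a weight with a pivot costs one comparison. The \emph{label} $\ell(a)\in\{0,\dots,2^L-1\}$ is the number of pivots below $w(a)$. Thus one comparison decides whether $\ell(a)<t$, and $L$ comparisons find $\ell(a)$.

Labels are nondecreasing in the weight, so $\OPT(M)$ is $\ell$-optimal. By Fact~\ref{fact:opt}, it follows that $\OPT(M)=\OPT(M^\ell)$. Whenever we pass to a dual matroid, we reverse the order of all weights and pivots.

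\paragraph{Sampling chains.}
A \emph{chain of height $h$} on a set $X$ is a random sequence
\[
\varnothing=S_{-1}\subseteq S_0\subseteq\dots\subseteq S_h=X,
\]
where for $i\ge1$ the set $S_{i-1}$ keeps each element of $S_i$ independently with probability $1/2$. In particular, $\E|S_0|=|X|/2^h$.

The next lemma refines the sampling lemma of~\cite{KKT95,Kar98}, replacing the rank by the distance from a given basis. The proof uses backwards analysis, as in~\cite{Cha98}.

\begin{lemma}\label{lem:sample}
Let $B$ be a basis of $M$, let $B'$ be a $c$-optimal basis, and let $(S_i)$ be a chain on $E\setminus B$. For $i\ge1$, the expected number of elements of $S_i\setminus S_{i-1}$ not supported by $B\cup S_{i-1}$ is at most $|B\setminus B'|$.
\end{lemma}
\begin{proof}
Condition on $S_i$ and write $S=S_{i-1}$. Call $a\in S_i$ \emph{essential} if $B\cup(S-a)$ does not support $a$. This event is independent of whether $a\in S$, which has probability $1/2$. So the expected number of essential elements outside $S$ equals the expected number inside $S$.

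Order $E$ by $c$, breaking ties in favor of $B'$. The greedy basis of $M$ in this order is $B'$, so no element of $B'$ is spanned by its predecessors. Hence the greedy basis of $M|(B\cup S)$ contains $B\cap B'$. It also contains every essential element of $S$. Since it has $|B|$ elements, $S$ has at most $|B\setminus B'|$ essential elements.
\end{proof}

\section{The Refinement Procedure}\label{sec:refine}

\subsection{Overview and Formal Algorithm}

Our main subroutine reduces a matroid to minors on which the label is constant.

\begin{definition}
An \emph{$\ell$-reduction} of $M$ is a pair $(K,M')$, where $K\subseteq E$ and $M'$ is a direct sum of minors of $M$ on disjoint subsets of $E\setminus K$, called \emph{pieces}. We require that:
\begin{itemize}
\item all elements of a piece have the same label, and this label is known;
\item $K\cup B$ is a basis of $M$ for every basis $B$ of $M'$;
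\item $\OPT(M)=K\cup\OPT(M')$.
\end{itemize}
\end{definition}

All bases of $M'$ take the same number of elements from each piece. So every $K\cup B$ has the same total label as $\OPT(M)$. An $\ell$-reduction therefore yields an $\ell$-optimal basis with no further comparisons.

\begin{lemma}\label{lem:refine}
Given an $n$-element matroid and a ruler of depth $L$, the procedure \Refine\ finds an $\ell$-reduction with at most $f(L)\,n$ expected comparisons, where $f(L)=\sqrt L\cdot2^{O((\log\log L)^2)}$ as $L\to\infty$.
\end{lemma}

The procedure is Algorithm~\ref{alg:refine}. For $L>4$, we fix
\[
b=\lceil\sqrt L\,\rceil,\qquad h=\lceil\log b\rceil,
\]
and keep these values throughout the section. We pad the ruler with pivots equal to $+\infty$ until its depth is $b^2$, which changes no label. Let $\ell_j(a)$ be the number formed by the first $jb$ of the $b^2$ bits of $\ell(a)$. Among elements that share a value of $\ell_{j-1}$, the next $b$ bits form the label for a ruler of depth $b$, made of $2^b-1$ of the original pivots.

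\begin{algorithm}[htbp]
\caption{$\Refine(M)$, with a ruler of depth $L$}\label{alg:refine}
\If{$L\le4$}{Find every label by binary search and \Return $(\varnothing,M^\ell)$.}
$K_0\gets\varnothing$, and $M_0\gets M$ as a single piece.\\
\For{$j=1,\dots,b$}{
  Let $B$ be the greedy basis of $M_{j-1}$ for a fresh uniformly random order.\\
  $K_j\gets K_{j-1}$.\\
  \ForEach{piece $N$ of $M_{j-1}$}{
    $(K,D)\gets\Advance(N,B\cap E(N))$, using the ruler for the next $b$ bits.\\
    Add $K$ to $K_j$, and add the summands of $(N/K\setminus D)^{\ell_j}$ to $M_j$ as pieces.
  }
}
\Return $(K_b,M_b)$.
\end{algorithm}

The subroutine \Advance\ finds the next $b$ bits of every label in a piece. It also returns elements $K$ to contract and elements $D$ to delete. It relies on a subroutine \LowRank, which in turn calls \Refine\ with a ruler of depth $b<L$. We analyze these from the inside out, assuming by induction that the recursive calls are correct. The \emph{size} of a call is its number of elements.

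\subsection{Matroids of Small Rank}

In this subsection and the next, $N$ is a matroid with $n$ elements, and $\ell$ denotes the labels for a ruler of depth $b$.

\begin{lemma}\label{lem:lowrank}
If $N$ has rank $d$, then $\LowRank(N)$ returns an $\ell$-optimal basis. Its calls to \Refine\ have expected total size $O(dh^2+nh/2^h)$. Outside these calls, it makes $O(nh)$ expected comparisons.
\end{lemma}

We would like to filter each new element $a$ against the current basis, by comparing $\ell(a)$ with the label of the heaviest basis element $e$ in its circuit. However, looking up $\ell(e)$ is too expensive here. Comparing $w(a)$ with $w(e)$ would be cheap, but might keep many elements that share the label of $e$. Algorithm~\ref{alg:lowrank} instead compares $a$ with a light \emph{witness} whose label is known to equal $\ell(e)$.

\begin{algorithm}[htbp]
\caption{$\LowRank(N)$}\label{alg:lowrank}
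Let $A_{-1}$ be any basis of $N$. If it is empty, return it.\\
Draw a chain $(S_i)$ of height $h$ on $E(N)\setminus A_{-1}$, and put $T_i=A_{-1}\cup S_i$.\\
\For{$i=0,\dots,h$}{
  For each $e\in A_{i-1}$, find the lightest element $m(e)$ of $C^*(e,A_{i-1})\cap T_{i-1}$.\\
  For each non-loop $a\in S_i\setminus S_{i-1}$, find the heaviest element $e(a)$ of $C(a,A_{i-1})-a$.\\
  Let $W_i$ be the set of those $a$ with $w(a)<w(m(e(a)))$.\\
  Call $\Refine(N|(A_{i-1}\cup W_i))$ to obtain an $\ell$-optimal basis $A_i$ of this restriction.
}
\Return $A_h$.
\end{algorithm}

\begin{proof}
We show by induction that $A_i$ is an $\ell$-optimal basis of $N|T_i$. This is trivial for $i=-1$.

In round $i$, we have $w(m(e))\le w(e)$, so $\ell(m(e))\le\ell(e)$. The optimality of $A_{i-1}$ in $N|T_{i-1}$ gives the reverse inequality. Hence $\ell(m(e))=\ell(e)$. A new non-loop $a\notin W_i$ therefore has $\ell(a)\ge\ell(e(a))$, and so $A_{i-1}$ supports it. Loops and the elements of $T_{i-1}$ are also supported by $A_{i-1}$. Thus $A_{i-1}\cup W_i$ supports all of $T_i$, and so does $A_i$.

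Each round uses Theorem~\ref{thm:setmax} twice and makes at most $n$ further comparisons. This gives $O(nh)$ expected comparisons in total.

It remains to bound the sets $W_i$. We may assume $d\ge1$. Clearly $\E|W_0|\le n/2^h$. For $i\ge1$, we condition on $T_i$ and use a union bound of the kind familiar from $\varepsilon$-nets~\cite{HW87}.

Consider a basis $A\subseteq T_i$ and a set $Y\subseteq T_i$ with $|Y|\le d$. Let $U(A,Y)$ consist of the elements $a\in T_i$ such that, for some $e\in A$, the element $a$ lies in $C^*(e,A)$ and is lighter than every element of $C^*(e,A)\cap(A\cup Y)$. There are at most $(3n/d)^{2d}$ pairs $(A,Y)$. For a fixed pair, $U(A,Y)$ is disjoint from $T_{i-1}$ with probability at most $2^{-|U(A,Y)|}$.

Now take $A=A_{i-1}$ and $Y=\{m(e):e\in A_{i-1}\}$. The lightest element of $C^*(e,A)\cap(A\cup Y)$ is then $m(e)$. So $U(A,Y)$ contains $W_i$ and is disjoint from $T_{i-1}$. Consequently,
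\[
\Pr[\,|W_i|\ge k\,]\le(3n/d)^{2d}\,2^{-k}
\qquad\text{and}\qquad
\E|W_i|\le2d\log(3n/d)+2.
\]
Since $\log y\le y$, we have $d\log(3n/d)\le dh+3n/2^h$. Each of the $h+1$ calls thus has expected size $O(dh+n/2^h)$.
\end{proof}

By Fact~\ref{fact:opt}, running \LowRank\ on $N^*$ and complementing its output also gives an $\ell$-optimal basis of $N$. The same bounds then hold with $d$ equal to the corank of $N$.

\subsection{Advancing from a Nearby Basis}

\begin{lemma}\label{lem:advance}
Let $B$ be a basis of $N$, and let $\Delta$ be the minimum of $|B\setminus B'|$ over all $\ell$-optimal bases $B'$. Then $\Advance(N,B)$ finds every label, and returns sets $K\subseteq\OPT(N)$ and $D\subseteq E(N)\setminus\OPT(N)$. Its calls to \Refine\ have expected total size $O(\Delta h^3+nh^2/2^h)$. Outside these calls, it makes $O(nh^2)+b\,\E|K\cup D|$ expected comparisons.
\end{lemma}

The procedure is Algorithm~\ref{alg:advance}, and it does not need to know $\Delta$. The first time an element is added to $K$ or $D$, we find its label by binary search and store it. The matroid $N$ is not changed during the procedure.

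\begin{algorithm}[htbp]
\caption{$\Advance(N,B)$}\label{alg:advance}
$K\gets\varnothing$, $D\gets\varnothing$, $B_{-1}\gets B$.\\
Draw a chain $(S_i)$ of height $h$ on $E(N)\setminus B$.\\
\For{$i=0,\dots,h$}{
  For each $a\in S_i\setminus S_{i-1}$, find the heaviest element $e(a)$ of $C(a,B_{i-1})$ and add it to $D$.\\
  Let $V_i$ be the set of those $a$ with $\ell(a)<\ell(e(a))$.\\
  Find an $\ell$-optimal basis $B_i$ of $N|(B_{i-1}\cup V_i)$ by running \LowRank\ on its dual.
}
For each $a\notin B_h$, add the heaviest element of $C(a,B_h)$ to $D$, and give its label to $a$.\\
For each $e\in B_h$, add the lightest element of $C^*(e,B_h)$ to $K$, and give its label to $e$.\\
\Return $(K,D)$.
\end{algorithm}

\begin{proof}
The claims about $K$ and $D$ follow from Fact~\ref{fact:cycle}, since we use only circuits and cocircuits of $N$ itself.

We show by induction that $B_i$ is an $\ell$-optimal basis of $N|(B\cup S_i)$. Suppose this holds for $i-1$. The element $e(a)$ has the largest label in $C(a,B_{i-1})$. So $V_i$ consists of exactly the elements of $S_i\setminus S_{i-1}$ that $B_{i-1}$ does not support. Hence $B_{i-1}\cup V_i$ supports all of $B\cup S_i$, and so does $B_i$. In particular, $B_h$ is $\ell$-optimal in $N$.

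Next, let $a\notin B_h$, and let $e$ be the heaviest element of $C(a,B_h)$. Then $\ell(a)\le\ell(e)$ because $w(a)\le w(e)$, and $\ell(a)\ge\ell(e)$ by optimality. So $a$ receives the correct label. The dual argument applies to the elements of $B_h$.

For the size of the recursive calls, note that $B_{i-1}$ and $B\cup S_{i-1}$ support the same elements. Lemma~\ref{lem:sample} therefore gives $\E|V_i|\le\Delta$ for $i\ge1$, while $\E|V_0|\le n/2^h$. The matroid $N|(B_{i-1}\cup V_i)$ has corank $|V_i|$. By Lemma~\ref{lem:lowrank}, the expected total size is
\[
\sum_{i=0}^hO\big(h^2\,\E|V_i|+nh/2^h\big)=O(\Delta h^3+nh^2/2^h).
\]

Finally, we count the other comparisons. The $h+1$ runs of \LowRank\ cost $O(nh^2)$. The $h+3$ uses of Theorem~\ref{thm:setmax} cost $O(nh)$. Each test $\ell(a)<\ell(e(a))$ takes at most one comparison, because $\ell(e(a))$ is stored. The binary searches cost $b\,|K\cup D|$.
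\end{proof}

\subsection{Bounding the Distances}

We now explain why a random greedy basis is a good starting point. Let $g$ be uniform on $[0,1]^E$. For a nonempty family $\mathcal F$ of subsets of $E$, define
\[
\Phi(\mathcal F)=\E_g\Big[\min_{X\in\mathcal F}g(X)\Big].
\]
This potential lies in $[0,|E|]$, and it can only increase when $\mathcal F$ shrinks. The next lemma says that a subfamily can be far from a random greedy basis only if the increase is large. Its threshold argument is borrowed from the isolation lemma~\cite{MVV87}.

\begin{lemma}\label{lem:distance}
Let $\mathcal F$ be the family of bases of a matroid with at most $n$ elements, and let $\mathcal G\subseteq\mathcal F$ be nonempty. If $B$ is the greedy basis for a uniformly random order, then
\[
\E\Big[\min_{B'\in\mathcal G}|B\setminus B'|\Big]\le2\sqrt{n\,(\Phi(\mathcal G)-\Phi(\mathcal F))}.
\]
\end{lemma}
\begin{proof}
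Generate the order from $g$, so that $B$ minimizes $g$ over $\mathcal F$. Let $B'$ minimize $g$ over $\mathcal G$.

For an element $e$, let $\theta_e$ be the least $t\geq 0$ such that $\{a\ne e:g(a)\le t\}$ spans $e$, or $\infty$ if there is no such $t$. This threshold does not depend on $g(e)$. Fix $u>0$, and call $e$ \emph{marginal} if $\theta_e-u<g(e)\le\theta_e$. The number $Z$ of marginal elements satisfies $\E Z\le un$.

Take the bijection $\phi$ from Fact~\ref{fact:exchange}, and let $e\in B\setminus B'$. Since $e$ belongs to the greedy basis, $g(e)\le\theta_e$. Since $B-e+\phi(e)$ is a basis, $e$ lies in $C(\phi(e),B)$. By optimality, every element of this circuit has value at most $g(\phi(e))$, so $\theta_e\le g(\phi(e))$.

Thus $g(\phi(e))-g(e)$ is always nonnegative, and it is at least $u$ unless $e$ is marginal. Summing over $e$ gives
\[
g(B')-g(B)\ge u\,(|B\setminus B'|-Z).
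\]
Taking expectations, $\E|B\setminus B'|\le(\Phi(\mathcal G)-\Phi(\mathcal F))/u+un$. The lemma follows by optimizing $u$.
\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Lemma~\ref{lem:refine}]
We use induction on $L$. The case $L\le4$ is immediate, so let $L>4$.

\paragraph{Correctness.}
We claim that $(K_j,M_j)$ is an $\ell_j$-reduction of $M$. This holds for $j=0$. In stage $j$, Lemma~\ref{lem:advance} supplies the labels $\ell_j$, so the new pieces can be constructed. For each old piece $N$, Facts~\ref{fact:opt} and~\ref{fact:cycle} give
\[
\OPT(N)=K\cup\OPT\big((N/K\setminus D)^{\ell_j}\big).
\]
They also show that adding $K$ to any basis of $(N/K\setminus D)^{\ell_j}$ gives a basis of $N$. That basis is $\ell_j$-optimal, since it has the same total label as $\OPT(N)$. The claim follows, and $\ell_b=\ell$.

\paragraph{Bounding the total distance.}
Let $\mathcal F_j=\{K_j\cup X:X\text{ is a basis of }M_j\}$. Let $\mathcal G_j$ consist of the members of $\mathcal F_{j-1}$ with least total $\ell_j$-label. The preceding paragraph shows that
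\[
\mathcal F_j\subseteq\mathcal G_j\subseteq\mathcal F_{j-1}.
\]
Hence the nonnegative numbers $\omega_j=\Phi(\mathcal G_j)-\Phi(\mathcal F_{j-1})$ sum to at most $n$ in every execution.

Let $\Delta_j$ be the sum of the distances $\Delta$ over the calls to \Advance\ in stage $j$. This is the distance from $B$ to the nearest $\ell_j$-optimal basis of $M_{j-1}$. The families $\mathcal F_{j-1}$ and $\mathcal G_j$ are determined before the random order of stage $j$ is drawn. The common part $K_{j-1}$ contributes equally to both potentials. So Lemma~\ref{lem:distance} bounds the conditional expectation of $\Delta_j$ by $2\sqrt{n\omega_j}$. By Cauchy--Schwarz,
\[
\sum_{j=1}^b\E\Delta_j\le2\sqrt n\;\E\sum_{j=1}^b\sqrt{\omega_j}\le2n\sqrt b.
\]

\paragraph{Bounding the number of comparisons.}
In each stage the pieces have at most $n$ elements in total. An element placed in $K$ or $D$ is absent from all later stages, so the binary searches cost at most $bn$ overall. By Lemma~\ref{lem:advance}, the expected number of comparisons outside recursive calls is $O(bnh^2)$. Since $2^h\ge b$, the recursive calls have expected total size
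\[
O\big(h^3\cdot n\sqrt b+b\cdot nh^2/2^h\big)=O(h^3\sqrt b\;n).
\]
Given its input, each recursive call costs at most $f(b)$ expected comparisons per element. For an absolute constant $C$, we may therefore take
\[
f(L)=Ch^2b+Ch^3\sqrt b\;f(b).
\]
Write $\rho(L)=1+f(L)/\sqrt L$. Since $b\le2\sqrt L$, we get
\[
\rho(L)\le O(\log^3L)\cdot\rho\big(\lceil\sqrt L\,\rceil\big).
\]
The depth falls to at most $4$ after $O(\log\log L)$ steps. Hence $\rho(L)\le(\log L)^{O(\log\log L)}=2^{O((\log\log L)^2)}$.
\end{proof}

\section{The Final Algorithm}

It remains to build a ruler and to finish the problem inside the pieces.

\begin{algorithm}[htbp]
\caption{Minimum-weight basis of $M$}\label{alg:final}
Sample each element independently with probability $1/\lceil\log(n+1)\rceil$, and sort the sample.\\
Place a pivot just above each sampled weight, and pad to depth $L=\lceil\log(n+1)\rceil$.\\
$(K,M')\gets\Refine(M)$.\\
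Sort each piece of $M'$ and run the greedy algorithm on it.\\
\Return $K\cup\OPT(M')$.
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Algorithm~\ref{alg:final} is correct by the definition of an $\ell$-reduction. A comparison with a pivot is simulated by a comparison with the corresponding sampled element.

Sorting the sample takes $O(n)$ expected comparisons. For each element $a$, the number $s(a)$ of elements sharing its label has expectation $O(\log n)$. By concavity, sorting the pieces takes
\[
O\Big(\sum_a\E\log(2s(a))\Big)=O(n\log\log n)
\]
expected comparisons. The dominant cost is $f(L)\,n$, which Lemma~\ref{lem:refine} bounds as required.

Every matroid that arises is a minor of $M$ or $M^*$, or a direct sum of such minors. The algorithm uses them only to compute bases, fundamental circuits and fundamental cocircuits. In every execution, the calls made directly by a call to \Refine\ have total size at most $b(h+1)^2$ times its own size. The product of these factors over all recursion depths is $L^{O(1)}$. So the number of oracle queries is always polynomial, and so is the running time outside the uses of Theorem~\ref{thm:setmax}.
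\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
For the upper bound, fix a basis $A_{-1}$, and draw a chain of height $h=\lceil\log(n/r)\rceil$ on the remaining elements. For $i=0,\dots,h$, we compute $A_i=\OPT(M|(A_{-1}\cup S_i))$ as follows. Use Theorem~\ref{thm:setmax} to discard each $a\in S_i\setminus S_{i-1}$ that is the heaviest element of $C(a,A_{i-1})$. Then apply Theorem~\ref{thm:main} to $A_{i-1}$ and the surviving elements.

The filtering costs $\sum_iO(r+\E|S_i|)=O(n)$. At most $r$ elements survive each round in expectation: for $i=0$ this follows from the choice of $h$, and for $i\ge1$ from Lemma~\ref{lem:sample} with $c=w$. The remaining cost is thus $(h+1)\,r(\log n)^{1/2+o(1)}$. This is $O(n)$ if $n/r\ge\log^2n$. Otherwise $h=O(\log\log n)$, which is absorbed in the $o(1)$.

For the lower bound, the rank-one uniform matroid requires $n-1$ comparisons. This suffices when $r<\sqrt n$. When $r\ge\sqrt n$, apply Theorem~\ref{thm:lower} to $2r$ elements with $q=\Theta(\log n)$, and pad with loops. The matroids constructed in its proof have rank at most half their size.
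\end{proof}

\section{The Lower Bound}

We now prove Theorem~\ref{thm:lower}. Set
\[
H=\Big\lfloor\tfrac14\log(n/q)\Big\rfloor\ge8,\qquad\delta=\frac1{8\sqrt H}<\frac1{20}.
\]
We will use the inequalities $n\ge16^Hq$ and $4^H\le n\le2^q$.

\subsection{The Hard Instances}

We build a binary tree whose nodes are dyadic subintervals of $[0,1)$. A node $x$ has length $|x|$ and a \emph{density} $d(x)$. The root is $[0,1)$, with density $1/2$. A node is \emph{internal} if $|x|>2^{-H}$ and $|d(x)-1/2|<1/4$, and otherwise it is a \emph{leaf}. The children of an internal node $x$ are its left half $x_0$ and its right half $x_1$, with
\[
d(x_0)=d(x)+\delta,\qquad d(x_1)=d(x)-\delta.
\]
All densities lie in $[1/5,4/5]$. For an internal node $x$, put $\sigma_x=\delta n|x|$. Our parameters ensure that
\begin{equation}\label{eq:sigma}
\frac{\sigma_x^2}{8n}\ge\frac{n\,4^{-H}}{512H}\ge\frac{4^Hq}{512H}\ge16q.
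\end{equation}

\begin{claim}\label{clm:mass}
$\sum_{x\text{ internal}}\sigma_x\ge\frac3{32}\,n\sqrt H$.
\end{claim}
\begin{proof}
Along the path to a uniformly random point of $[0,1)$, the density performs a simple random walk with steps $\pm\delta$. By Kolmogorov's inequality, it moves a distance $1/4$ within $H$ steps with probability at most $16H\delta^2=1/4$. So the point lies in at least $3H/4$ internal nodes in expectation. That is, $\sum_x|x|\ge3H/4$.
\end{proof}

Let $U$ be the set of endpoints of the leaves. It consists of $0$, $1$ and the midpoints of the internal nodes. For $u\in U$, define
\[
R(u)=n\sum_{\text{leaves }z\subseteq[0,u)}d(z)\,|z|.
\]
Then $R$ is increasing, $R(1)=n/2$, and $R$ increases by $n\,d(x)|x|$ across every node $x$.

To draw an instance, choose the weights $w(a)$ independently and uniformly from $[0,1)$, and let $F_u=\{a:w(a)<u\}$. Declare a set $I$ independent if $|I\cap F_u|\le\lfloor R(u)\rfloor$ for every $u\in U$. This is a nested matroid, with rank function
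\begin{equation}\label{eq:rank}
\operatorname{rank}(A)=\Big\lfloor\min_{u\in U}\psi_A(u)\Big\rfloor,\qquad\text{where }\psi_A(u)=R(u)+|A\setminus F_u|.
\end{equation}
Indeed, each $\lfloor\psi_A(u)\rfloor$ is an upper bound. A maximal independent subset of $A$ attains this bound at the largest $u$ whose constraint is tight.

Define the \emph{imbalance} of $A$ at an internal node $x$ to be
\[
\operatorname{imb}_x(A)=|\{a\in A:w(a)\in x_0\}|-|\{a\in A:w(a)\in x_1\}|.
\]
If $x$ has endpoints $\alpha,\beta$ and midpoint $\mu$, a direct calculation gives
\begin{equation}\label{eq:mid}
\psi_A(\mu)-\frac{\psi_A(\alpha)+\psi_A(\beta)}2=\frac{\sigma_x-\operatorname{imb}_x(A)}2.
\end{equation}
So the constraint at $\mu$ is irrelevant to the rank of $A$ whenever the imbalance is at most $\sigma_x$.

We also need a description of the optimal basis. Call the weights \emph{typical} if, for every leaf $z$, the first tenth of $z$ contains at most $0.15\,n|z|$ weights and the first nine tenths contain at least $0.85\,n|z|$ weights.

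\begin{claim}\label{clm:typical}
The weights are typical with probability at least $1-2^{-q}$. In that case, $\OPT(M)$ contains every element whose weight is in the first tenth of a leaf, and no element whose weight is in the last tenth of a leaf.
\end{claim}
\begin{proof}
There are at most $2^{H+1}$ conditions. By Hoeffding's inequality, each fails with probability at most $\exp(-n4^{-H}/200)\le e^{-16q}$.

For a leaf $z=[\alpha,\beta)$, let $k_z=\lfloor R(\beta)\rfloor-\lfloor R(\alpha)\rfloor$. This is within $1$ of $n\,d(z)|z|$. Since $n|z|\ge20$, it lies between $0.15\,n|z|$ and $0.85\,n|z|$. For typical weights, each leaf $z$ therefore holds at least $k_z$ elements. By induction from left to right, the greedy algorithm takes exactly the $k_z$ lightest of them. The claim follows.
\end{proof}

\subsection{Simulating the Oracle}

Fix a deterministic algorithm that stops after at most $T$ comparisons and $2^q$ rank queries, whatever answers it receives. We run it against a simulator that reveals the binary digits of the weights only as needed.

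The simulator keeps a dyadic interval $J(a)\ni w(a)$ for each element, initially $[0,1)$. Revealing the next digit of $w(a)$ halves $J(a)$. Each internal node is \emph{open} or \emph{closed}, and all are initially closed. The simulator follows three rules.

\begin{itemize}
\item \textbf{Comparisons.} To compare distinct elements $a$ and $a'$, repeatedly reveal a digit of the one with the longer interval (of $a$, if the lengths are equal) until the intervals are disjoint. We call each such step a \emph{probe at} the interval being halved.
\item \textbf{Opening.} Let $t_x=\lfloor\sigma_x/4\rfloor\ge\sigma_x/8$. After each comparison, repeat the following as long as possible. Take a closed internal node $x$ that is the root or has an open parent, and at which at least $t_x$ probes have been made. Open it, and reveal the next digit of every element with $J(a)=x$.
\item \textbf{Rank queries.} Answer as in \eqref{eq:rank}, but take the minimum only over $0$, $1$ and the midpoints of open nodes.
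\end{itemize}

If $x$ is open, then so are its ancestors, and no interval $J(a)$ contains $x$. So the revealed digits determine $F_\mu$ for the midpoint $\mu$ of $x$. Every action of the simulator thus depends only on revealed digits. It follows that, given the history, the weights are independent and each $w(a)$ is uniform on $J(a)$.

\begin{claim}\label{clm:probes}
The expected number of probes is at most $4T$.
\end{claim}
\begin{proof}
If one of the two intervals strictly contains the other, the next probe separates them with probability $1/2$. If they are equal, one probe leads to the first case. So each comparison uses at most four probes in expectation, given any history.
\end{proof}

\begin{lemma}\label{lem:simulate}
With probability at least $1-2^{-q}$, the simulator answers every rank query correctly.
\end{lemma}
\begin{proof}
Fix internal nodes $y\subseteq x$, and consider the first $t_x$ elements probed at $x$, or all of them if there are fewer. When an element is about to be probed at $x$, none of its later digits has been examined. We may therefore generate the process by taking its weight, at that moment, from a sequence of independent uniform points of $x$.

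Among the first $t_x$ points of this sequence, the expected number in $y$ is $t_x|y|/|x|\le\sigma_y/4$. By Hoeffding's inequality and \eqref{eq:sigma}, this number exceeds $\sigma_y/2$ with probability at most $\exp(-\sigma_y^2/(8n))\le e^{-16q}$. There are at most $4^H\le2^q$ pairs $(x,y)$. Call it a \emph{failure} if this happens for any pair.

Now consider a query $A$, and a node $y$ that is closed at the time of the query. We split $\operatorname{imb}_y(A)$ into two parts. Elements with $J(a)$ disjoint from $y$ contribute to neither.

The first part comes from elements with $J(a)\subsetneq y$. Let $x$ be the highest closed node containing $y$. Each of these elements has been probed at $x$, and fewer than $t_x$ probes have been made at $x$. Barring a failure, this part is at most $\sigma_y/2$.

The second part comes from elements with $J(a)\supseteq y$. Given the history, their contributions are independent, lie in $\{-1,0,1\}$, and have mean zero. Their sum exceeds $\sigma_y/2$ with probability at most $\exp(-\sigma_y^2/(8n))\le e^{-16q}$. There are at most $2^q\cdot2^H\le4^q$ choices of a query and a node.

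Therefore, except with probability $2\cdot4^qe^{-16q}\le2^{-q}$, every query $A$ satisfies $\operatorname{imb}_y(A)\le\sigma_y$ at every closed node $y$. By \eqref{eq:mid}, the value of $\psi_A$ at the midpoint of a closed node is then at least its value at one of the endpoints. Each endpoint is $0$, $1$ or the midpoint of a proper ancestor. By induction on depth, omitting the midpoints of closed nodes does not change the minimum in \eqref{eq:rank}.
\end{proof}

\begin{lemma}\label{lem:closed}
The probability that the simulation ends with some internal node closed, and nevertheless outputs $\OPT(M)$, is at most $2\cdot2^{-q}$.
\end{lemma}
\begin{proof}
Suppose some internal node is closed at the end. Let $x$ be the leftmost closed node of least depth, and let $Y=\{a:J(a)=x\}$. The history determines $x$, $Y$ and the output.

Every element with weight in $x$ belongs to $Y$, except for the fewer than $t_x$ elements probed at $x$. If the weights are typical, then
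\[
|Y|\ge0.85\,n|x|-t_x\ge n2^{-H}\ge10q.
\]
Given the history, the weights of $Y$ are independent and uniform on $x$, which is a union of leaves. Say that $a\in Y$ \emph{refutes} the output if either $a$ is in the output and $w(a)$ is in the last tenth of a leaf, or $a$ is not in the output and $w(a)$ is in the first tenth of a leaf. These events are independent, and each has probability $1/10$.

So the probability that $|Y|\ge10q$ and no element refutes the output is at most $0.9^{10q}\le2^{-q}$. By Claim~\ref{clm:typical}, a correct output requires either this event or atypical weights.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose the algorithm makes at most $T_0$ comparisons in expectation on every input. Stop it when it would exceed $T=12T_0$ comparisons or $2^q$ queries. By Markov's inequality, it still succeeds with probability at least $7/12$. Fixing its random bits gives a deterministic algorithm that succeeds with probability at least $7/12$ on our distribution.

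Run this algorithm against the simulator. By Lemmas~\ref{lem:simulate} and~\ref{lem:closed}, all internal nodes are opened with probability at least $7/12-3\cdot2^{-q}\ge1/2$. When that happens, Claim~\ref{clm:mass} shows that the number of probes is at least
\[
\sum_{x\text{ internal}}t_x\ge\frac18\sum_{x\text{ internal}}\sigma_x\ge\frac3{256}\,n\sqrt H.
\]
By Claim~\ref{clm:probes}, the expected number of probes is at most $48T_0$. Hence
\[
T_0=\Omega(n\sqrt H)=\Omega\big(n\sqrt{\log(n/q)}\big).\qedhere
\]
\end{proof}

\end{document}
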